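\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\SL{\operatorname{SL}}
\def\sym{\operatorname{sym}}
\def\tr{\operatorname{tr}}
\def\hgt{\operatorname{ht}}
\def\avg{\operatorname{avg}}
\def\E{\mathbf{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\sM{\mathsf{M}}
\def\ra{\mathrm{a}}
\def\rn{\mathrm{n}}
\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Mass equidistribution in half-integral weight]{Mass equidistribution of half-integral weight eigenforms in almost every weight}
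\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a holomorphic Hecke eigenform of weight $k+\frac12$ in the Kohnen plus space. We prove that the mass and the zeros of $g$ equidistribute on $\Gamma_0(4)\backslash\HH$ as $k\to\infty$ outside a set of density zero. The result is unconditional and applies to every eigenform of each remaining weight. Lester and Radziwi{\l}{\l} obtained equidistribution for all weights under the generalized Riemann hypothesis.

We show that the Fourier coefficients of $g$ concentrate on a sparse pseudorandom set of integers. The Bourgain--Tzafriri estimate for random submatrices then gives equidistribution, whatever the signs of the coefficients.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of main result}
By an \emph{eigenform} of weight $k+\frac12$ we mean a nonzero cusp form $g$ in the Kohnen plus space for $\Gamma_0(4)$ that is an eigenfunction of $T(p^2)$ for all odd primes $p$. Eigenforms are counted up to scalars, so there are $k/6+O(1)$ of them. Let $\mu$ be the hyperbolic probability measure on $\Gamma_0(4)\backslash\HH$, and let $\mu_g$ be the probability measure proportional to $y^{k+1/2}|g|^2\,d\mu$.

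\begin{theorem}\label{thm:main}
There is a set $\mathcal E\subset\mathbb N$ with
\[
\#(\mathcal E\cap[1,K])\ll K\exp\big(-(\log K)^{1/20}\big)
\]
such that for every $\Psi\in C_c(\Gamma_0(4)\backslash\HH)$,
\[
\max_g|\mu_g(\Psi)-\mu(\Psi)|\to0\qquad\text{as }k\to\infty,\ k\notin\mathcal E.
\]
The maximum is taken over all eigenforms of weight $k+\frac12$.
\end{theorem}

Rudnick's argument \cite{Rud}, in the form given in \cite{LR}, derives the equidistribution of zeros from that of mass.

\begin{corollary}
Let $\Omega\subset\Gamma_0(4)\backslash\HH$ be compact with $\mu(\partial\Omega)=0$. As $k\to\infty$ outside $\mathcal E$, every eigenform of weight $k+\frac12$ has $\frac k2\mu(\Omega)+o(k)$ zeros in $\Omega$.
\end{corollary}

Theorem \ref{thm:main} comes from a quantitative statement.

\begin{theorem}\label{thm:quant}
Fix $\Psi\in C_c^\infty(\Gamma_0(4)\backslash\HH)$. Among the $\asymp K^2$ eigenforms with $K<k\le2K$, all but $O_\Psi\big(K\exp(-2(\log K)^{1/20})\big)$ satisfy
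\[
\mu_g(\Psi)-\mu(\Psi)\ll_\Psi(\log K)^{-1/1000}.
\]
\end{theorem}

Lester and Radziwi{\l}{\l} \cite{LR} proved that one may take $\mathcal E=\emptyset$ under the generalized Riemann hypothesis, and asked whether unconditional results are possible. We do not prove that $\mathcal E$ may be taken empty, and that problem remains open. We know of no earlier unconditional proof that all eigenforms equidistribute along even one infinite sequence of weights.

\subsection{Motivation}
The convergence $\mu_g\to\mu$ is a holomorphic analogue of the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS}. In integral weight it is a theorem of Holowinsky and Soundararajan \cite{HS}, whose proof uses Watson's formula and the multiplicativity of Fourier coefficients. Neither is available in half-integral weight. The squares of the coefficients are central values $L(\frac12,f\otimes\chi_d)$ of twists of the Shimura lift $f$, and the relevant range is $d\asymp k$. As explained in \cite[\S2]{LR}, Poisson summation makes no progress on the first moment in this range.

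The essential feature of Theorem \ref{thm:quant} is that it has fewer exceptions than there are weights. One expects $\mu_g(\Psi)-\mu(\Psi)$ to have mean square about $1/K$. Even a sharp bound for this variance would therefore allow $\asymp K$ exceptional forms, which could spoil every weight.

\subsection{Overview of proof}
Following Holowinsky \cite{Hol}, we express $\mu_g(\Psi)$ as an integral over horocycles of height about $1/Y$. We take $Y$ to be a power of $\exp((\log K)^{1/20})$. The integral is a quadratic form in the Fourier coefficients $c(n)$ with $n\asymp KY$. If $\mu(\Psi)=0$, its matrix has bounded norm and small entries. By a principle of Bourgain and Tzafriri \cite{BT,Tr}, a sparse random principal submatrix of such a matrix has small norm. It therefore suffices to show that $|c(n)|^2$ concentrates on a sparse set that looks random.

As in the work of Radziwi{\l}{\l} and Soundararajan \cite{RaS}, the size of a central value is governed by a sum over primes,
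\[
X(n)=\sum_{p\in\cP}\frac{\lambda(p)\chi_n(p)}{\sqrt p}.
\]
This sum has mean $0$ and variance about $\cL=\sum_{p\in\cP}1/p$. Weighting by $|c(n)|^2$ should move its mean to $\cL$. Our sparse set is $\{n:X(n)\approx\cL\}$. Both the failure of $n$ to lie in this set and the failure of the set to look random near $n$ are detected by polynomials in the shifts $X(n+l)$.

It remains to estimate first moments of central values, of length $N$, twisted by such polynomials. We bound their fluctuations in mean square by about $1/N$. Since $N\approx KY$, this leaves about $K/Y$ exceptional forms. To prove the bound, we write the moment as the inner product of $f$ with a sum of products of two metaplectic incomplete Eisenstein series, and apply Bessel's inequality and mixing. Related uses of these two tools appear in \cite{BR,Ven} and, for products of half-integral weight forms, in \cite{Nel}. Bir\'o \cite{Bi} found a related exchange between triple products of weights $0$ and $\frac12$.

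\subsection{Plan for the paper}
Sections \ref{sec:prelim} and \ref{sec:horo} contain preliminaries and the unfolding to horocycles. In \S\ref{sec:key} we deduce the main results from Theorem \ref{thm:transfer}, which bounds the mass carried by a polynomial weight. That theorem is proved in \S\ref{sec:reduction} and \S\ref{sec:variance}. Two appendices supply facts about Eisenstein series and special functions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $K$ be large. Put
\[
\Lambda=\log K,\qquad Y=\exp(3\Lambda^{1/20}),\qquad
\cP=\{p:\Lambda^{3/20}<\log p\le\Lambda^{4/5}\},
\]
so that $\cL:=\sum_{p\in\cP}1/p=\frac{13}{20}\log\Lambda+O(1)$. We fix a sufficiently small absolute constant $\delta>0$. The letter $\eta$ denotes positive constants that may depend on $\delta$. Constants in exponents $O(\delta)$ are absolute. We write $e(x)=e^{2\pi ix}$ and $d^\times y=dy/y$, and $\mu(n)$ is the M\"obius function when $n$ is an integer. On a quotient of finite volume, $\avg$ denotes the mean value.

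Fix the parity of $k$, and let $\cF$ be the set of eigenforms with $K<k\le2K$ of that parity. Let $\chi_n=\big(\frac{(-1)^kn}{\cdot}\big)$. Let $\cD$ be the set of $d\ge1$ for which $(-1)^kd$ is a fundamental discriminant, counting $1$ as such.

We write $\Gamma=\SL_2(\Z)$ and
\[
\ra(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
\rn(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad
\bar\rn(\xi)=\begin{pmatrix}1&0\\\xi&1\end{pmatrix}.
\]

\subsection{Eigenforms}
Let $g\in\cF$ and $\kappa=k+\frac12$. Let $f$ be the Shimura lift of $g$, of weight $2k$ and level one. Its Hecke eigenvalues $\lambda_g(n)$ are normalized so that Deligne's bound is $|\lambda_g(n)|\le\tau(n)$. Let $G$ be a multiple of $y^{\kappa/2}g$ with $d\mu_g=|G|^2d\mu$, and write
\[
G(x+iy)=\sum_{n\ge1}c(n)b_n(y)e(nx),\qquad
b_n(y)^2=\frac{(4\pi ny)^\kappa e^{-4\pi ny}}{n\Gamma(\kappa)}.
\]
The measure $b_n(y)^2dy/y^2$ has mass $4\pi/(\kappa-1)$ and concentrates at $4\pi ny\sim\kappa$. Each $n$ with $c(n)\ne0$ is uniquely $d\ell^2$ with $d\in\cD$. By \cite{KZ} and the duplication formula,
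\begin{gather}
|c(d)|^2=c_0\frac{L(\frac12,f\otimes\chi_d)}{L(1,\sym^2f)},\label{eq:KZ}\\
c(d\ell^2)=c(d)a_d(\ell),\qquad
a_d(\ell)=\sum_{b\mid\ell}\frac{\mu(b)\chi_d(b)}{\sqrt b}\lambda_g(\ell/b),\notag
\end{gather}
where $c_0>0$ is absolute. We have $\Lambda^{-1}\ll L(1,\sym^2f)\ll\Lambda^3$ by \cite{HL} and Deligne's bound.

A unimodular planar lattice has $O(1+R)$ primitive vectors of length at most $\sqrt R$. Integrating $|G|^2$ over $y\ge1/R$ thus gives Hecke's bound
\begin{equation}\label{eq:hecke}
\sum_{n\le N}|c(n)|^2\ll N+K.
\end{equation}

\subsection{Large sieves and mixing}
Let $M,D\le K^{O(1)}$. The large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI} gives the case $i=1$ of
\begin{equation}\label{eq:DI}
\sum_{g\in\cF}\Big|\sum_{m\le M}\alpha_m\lambda_g(m)\Big|^{2i}
\ll K^{o(1)}(K^2+M^i)\|\alpha\|_2^{2i}\qquad(i=1,2).
\end{equation}
For $i=2$, write the square of the inner sum as $\sum_b\sum_{m,m'}\alpha_{bm}\alpha_{bm'}\lambda_g(mm')$, and use Minkowski's inequality in $b$ and the divisor bound. Heath-Brown's quadratic large sieve \cite{HB} gives
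\begin{equation}\label{eq:HB}
\sum_{m\le M}\mu(m)^2\Big|\sum_{d\in\cD,\ d\le D}\alpha_d\chi_d(m)\Big|^2\ll K^{o(1)}(M+D)\|\alpha\|_2^2.
\end{equation}

Let $u,u'$ be smooth functions on a congruence quotient of $\SL_2(\R)$. Let $\mathcal S(u)$ be the sum of the $L^2$-norms, for the probability measure, of $u$ and of its derivative along $\mathrm{SO}(2)$. The Kim--Sarnak exponent $7/64$ \cite{KS} and the standard bounds for matrix coefficients (see \cite[\S9]{Ven}) give, uniformly in the level and in $T\ge1$,
\begin{equation}\label{eq:mixing}
\avg_x u(x\ra(T)^{-1})u'(x\ra(T))=\avg u\cdot\avg u'+O_\eps\big(T^{-25/32+\eps}\mathcal S(u)\mathcal S(u')\big).
\end{equation}

\subsection{Square parts}
The zero density theorem of Brumley, Thorner and Zaman \cite{BTZ} shows that the functions $L(s,\sym^2f)$, $g\in\cF$, have $O(K^{O(1-\sigma)})$ zeros in total in $\Re s\ge\sigma$, $|\Im s|\le K$. So all but $O(K^{1/2})$ of them have no zeros in $\Re s\ge1-\eta$, $|\Im s|\le K$. Call the corresponding forms \emph{regular}. By the explicit formula, regular forms satisfy
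\begin{equation}\label{eq:regular}
\sum_{p\le x}\lambda_g(p)^2\log p=x+O\Big(\frac x{\log x}\Big)\quad(Y\le x\le K),\qquad
\sum_{p\in\cP}\frac{\lambda_g(p)^2}p=\cL+O(1).
\end{equation}

\begin{lemma}\label{lem:square}
Let $\Sigma_d(x)=\sum_{\ell\le x}a_d(\ell)^2$. For $x,R\ge1$,
\[
\Sigma_d(x)\ll x(\log2x)^{O(1)},\qquad \Sigma_d(x/R)\ll R^{-1/2}\log(2x)\Sigma_d(x).
\]
If $g$ is regular and $Y\le x\le K$, then $\Sigma_d(x)\gg x/\Lambda$.
\end{lemma}

\begin{proof}
The first bound follows from $|a_d|\le\tau^2$. The last follows from \eqref{eq:regular} by keeping only prime $\ell$.

For the second, note that $a_d(p)=\lambda_g(p)+O(p^{-1/2})$ and $a_d(p^2)=\lambda_g(p)^2-1+O(p^{-1/2})$. For $p$ larger than an absolute constant, we may thus choose $q_p\in\{p,p^2\}$ with $a_d(q_p)^2\ge\frac1{10}$. Sum $a_d(\ell q_p)^2\log p$ over $\ell\le x/R$ and over such $p\le\sqrt R$ with $p\nmid\ell$. The sum is at most $\Sigma_d(x)\log x$. By multiplicativity it is at least $(c\sqrt R-O(\log2x))\Sigma_d(x/R)$, with $c>0$ absolute. This gives the claim unless $\sqrt R\ll\log 2x$, when the claim is trivial.
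\end{proof}

\subsection{Weights}
A \emph{weight} is a real function $w(\lambda,n)$ of $\lambda=(\lambda_p)\in[-2,2]^\cP$ and of an integer $n$ modulo $\Pi=\prod_{p\in\cP}p$. We write $w_g(n)$ for its value at $\lambda_p=\lambda_g(p)$. The basic example is
\[
X(n)=\sum_{p\in\cP}\lambda_p\chi_n(p)p^{-1/2}.
\]

\begin{definition}
Let $Z=\exp(\Lambda^{0.96})=K^{o(1)}$. A weight is \emph{short} if it is a sum of at most $Z$ terms $\alpha(n)\prod\lambda_p^{i_p}$, where $|\alpha|\le Z$, $\prod p^{i_p}\le Z$, and $\alpha$ is periodic modulo a divisor of $\Pi$ that is at most $Z$.
\end{definition}

Let $\sigma_0$ be the semicircle probability measure on $[-2,2]$. For $|x|<1$ put $d\sigma_x=(1-x^2)(1-x\lambda+x^2)^{-2}d\sigma_0$. By Lemma \ref{lem:orth}, this is a probability measure with mean $2x$. We use two expectations. In both, the pairs $(\lambda_p,n\bmod p)$ are independent for different $p$.
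\begin{itemize}
\item Under $\E_g$, we have $\lambda_p=\lambda_g(p)$, and the class $n\bmod p$ has probability
\[
\frac1p\Big(1+\frac{\sqrt p}{p+1}\lambda_g(p)\chi_n(p)\Big).
\]
\item Under $\E$, the class $n\bmod p$ is uniform, and given this class, $\lambda_p$ has law $\sigma_x$ with $x=\chi_n(p)/\sqrt p$.
\end{itemize}
Both are invariant under $n\mapsto\ell^2n$ for $(\ell,\Pi)=1$.

\section{Brief review of unfolding to horocycles}\label{sec:horo}

This section adapts a device of Holowinsky \cite{Hol}, which is also used in \cite{LR}. Let $\hgt(z)=\max_{\gamma\in\Gamma}\Im\gamma z$.

\begin{lemma}\label{lem:cusp}
For $R\ge1$ we have $\mu_g(\hgt>R)\ll\Lambda R^{-1/4}$.
\end{lemma}

\begin{proof}
The parts of $g(z/4)$ with even and with odd Fourier index form a vector-valued modular form of level one with unitary multiplier (see \cite{Ko} and \cite[\S5]{EZ}). Hence $\rho(z)=|G(z/4)|^2+|G(z/4+\frac12)|^2$ is $\Gamma$-invariant. Since $|G(z)|^2\le\rho(4z)$ and $\hgt(4z)\ge\hgt(z)/4$,
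\[
\mu_g(\hgt>R)\ll\sum_n|c(n)|^2\int_{R/16}^\infty b_n(y)^2\frac{dy}{y^2}
\ll\frac1K\sum_{n\le CK/R}|c(n)|^2+e^{-R/8},
\]
with $C$ absolute. Write $n=d\ell^2$ and apply Lemma \ref{lem:square} for each $d$. The last sum is then $\ll\Lambda R^{-1/4}\sum_{n\le CK}|c(n)|^2$, and \eqref{eq:hecke} applies.
\end{proof}

Fix a nonnegative $h\in C_c^\infty(0,\infty)$, positive on $[\frac1{100},1]$, with $\int h(t)t^{-2}dt=1$.

\begin{lemma}\label{lem:horo}
Let $R\ge2$ and $a\in\Z$. Let $\Phi$ be invariant under $\Gamma_1(4q^2)$ and satisfy $|\Phi(z)|\le|G(z)G(z+a/q)|$. Then
\[
\frac1R\int_0^\infty h(Ry)\int_0^1\Phi(x+iy)\frac{dx\,dy}{y^2}=\avg\Phi+O\big(q^{O(1)}\Lambda R^{-1/9}\big).
\]
\end{lemma}

\begin{proof}
The left side is $\avg(\Phi E_R)$, where $E_R$ is the incomplete Eisenstein series for $\Gamma_1(4q^2)$ attached to $h(Ry)$, normalized to have mean one. This series counts primitive vectors of length $\asymp\sqrt R$, in a congruence class, in a unimodular lattice whose shortest vector has length $\hgt(z)^{-1/2}$. It is $O(q^{O(1)})$. M\"obius inversion and the trivial lattice point estimate give
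\[
E_R(z)-1\ll q^{O(1)}\log(R)\min\big(1,\hgt(z)/R\big)^{1/2}.
\]
Now apply Cauchy--Schwarz and Lemma \ref{lem:cusp}.
\end{proof}

The factor $R^{-1}\int h(Ry)b_n(y)^2dy/y^2$ is $\ll1/(KR)$ for all $n$, and is $\gg1/(KR)$ for $KR/2\le n\le5KR$. It is exponentially small unless $n\asymp KR$.

\begin{corollary}\label{cor:long}
Let $w\ge0$ be short and let $N\ge K^{1+\delta/4}$. For every $g\in\cF$,
\[
\frac1N\sum_{N/2\le n\le5N}|c(n)|^2w_g(n)\ll\E_gw+K^{-\eta}.
\]
\end{corollary}

\begin{proof}
Let $q\mid\Pi$. The function $G(z+a/q)\overline{G(z)}$ is $\Gamma_1(4q^2)$-invariant. We claim that its mean is $\E_g\,e(an/q)$.

Normalize $T(p^2)$ to have eigenvalue $\lambda_g(p)$. It is $p^{-1}$ times the sum of $p^2+p$ unitary slash operators from one double coset \cite[Theorem 1.7]{Sh}. These all have the same matrix coefficient at $G$, which is therefore $\lambda_g(p)/(p+1)$. Among them are $p-1$ operators that multiply $c(n)$ by $\epsilon_ae(an/p)$, where $|\epsilon_a|=1$ and $\sum_{a\ne0}\epsilon_ae(an/p)=\sqrt p\,\chi_n(p)$. For $q=p$ the mean is thus $\bar\epsilon_a\lambda_g(p)/(p+1)$, which equals $\E_g\,e(an/p)$. The same argument with $T(q^2)=\prod_{p\mid q}T(p^2)$ proves the claim in general.

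Expand $w_g$ into $K^{o(1)}$ additive characters with $q\le Z$, and apply Lemma \ref{lem:horo} with $R=N/K$. Positivity allows us to drop the terms outside $[N/2,5N]$.
\end{proof}

\section{The key arguments}\label{sec:key}

We need a version of Corollary \ref{cor:long} at the much smaller length $KY$. It is proved in \S\ref{sec:reduction} and \S\ref{sec:variance}, which do not use the present section.

\begin{theorem}\label{thm:transfer}
Fix $C\ge1$. Let $w\ge0$ be a short weight with $\E w^2\ll\Lambda^C$. For all but $O(K\Lambda^{O(1)}/Y)$ forms $g\in\cF$,
\[
\frac1{KY}\sum_{KY/C\le n\le CKY}|c(n)|^2\min(1,w_g(n))\ll\E_gw+\Lambda^{-1}.
\]
\end{theorem}

In proving Theorem \ref{thm:quant}, we may take $\Psi$ real, subtract its mean and rescale. So assume that $\mu(\Psi)=0$ and $|\Psi|\le1$. Implied constants may depend on $\Psi$. The Fourier coefficients $\Psi_l(y)$ of $x\mapsto\Psi(x+iy)$ satisfy
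\begin{equation}\label{eq:Psi}
\Psi_l(y)\ll\min\big(y^{1/4},(|l|y)^{-3}\big)\qquad(l\in\Z,\ y\le1).
\end{equation}
The first bound follows from the spectral expansion and \cite{KS}. The second follows by partial integration. Let $\sM_y$ be the Hermitian operator on $\ell^2(\Z)$ with matrix $(\Psi_{n-n'}(y))$. Then $\|\sM_y\|\le1$ and $\|\sM_y-\sM_{y'}\|\ll|\log(y/y')|$. Choose a set $\mathcal Y$ of $O(\Lambda)$ points in the support of $y\mapsto h(Yy)$ that is $\Lambda^{-1}$-dense in the variable $\log y$.

Put $H=\lceil Y^2\rceil$ and $j=\lceil\log H\rceil\asymp\Lambda^{1/20}$. In this section $\E_*$ denotes either $\E$, or $\E_g$ with $g$ regular.

\begin{lemma}\label{lem:gauss}
Let $(t_l)_{|l|\le H}$ be complex numbers with $\sum|t_l|\le4j$. Then
\[
\E_*\exp\Big(\sum_lt_lX(n+l)\Big)=\exp\Big(b\cL_*t_0+\frac{\cL_*}2\sum_lt_l^2+O\big(e^{-\Lambda^{3/20}/3}\big)\Big).
\]
Here $\cL_*=\cL+O(1)$ does not depend on $(t_l)$, and $b=1$ for $\E_g$, while $b=2$ for $\E$.
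\end{lemma}

\begin{proof}
Let $z_p=\lambda_pp^{-1/2}\sum_lt_l\chi_{n+l}(p)$. Since $p>2H$, the uniform average of $\chi_{n+l}(p)\chi_{n+l'}(p)$ is $1_{l=l'}-1/p$. Put $v_p=\lambda_g(p)^2$ for $\E_g$ and $v_p=1$ for $\E$. Up to errors $O(j^3p^{-3/2})$, we find
\[
\E_*z_p=bv_pt_0/p,\qquad \E_*z_p^2=v_p\sum_lt_l^2/p,\qquad \E_*|z_p|^3=0.
\]
Multiply the resulting estimates for $\E_*e^{z_p}$ over $p\in\cP$, and use \eqref{eq:regular}.
\end{proof}

\begin{proposition}\label{prop:weights}
There are short weights $w_0,w_1\ge0$ with $\E w_i^2\ll\Lambda^{O(1)}$ such that, for regular $g$,
\begin{enumerate}
\item $\E_gw_0+\E_gw_1\ll e^{-\cL/200}$;
\item the set $\cG=\{n\in\Z:w_{0,g}(n)<1,\ w_{1,g}(n)<1\}$ satisfies
\[
\|1_\cG\sM_y1_\cG\|\ll\Lambda^{-1/200}\qquad\text{whenever }h(Yy)\ne0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The first weight.} Let $m_0=\lceil\cL/200\rceil$ and
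\[
w_0=\big(10(X(n)-\cL)/\cL\big)^{2m_0}.
\]
The inequality $|u|\le e^{|u|-1}$ gives $w_0\ll e^{-\cL/100}\cosh(t(X-\cL))$ with $t=\frac1{10}+O(1/\cL)$. Lemma \ref{lem:gauss} now gives $\E_gw_0\ll e^{-\cL/200}$ and $\E w_0^2\ll\Lambda^{O(1)}$. The set where $w_0<1$ is
\[
\mathcal H=\{n:|X(n)-\cL|<\cL/10\}.
\]

\emph{A bounded cutoff.} Let $\phi(x)=\cos(x/\cL-1)^{2\lfloor\cL/2\rfloor}$. This is a convex combination of functions $e^{it(x-\cL)}$ with $|t|\le1$. It takes values in $[0,1]$ and satisfies
\begin{equation}\label{eq:phi}
\phi(x)\ge e^{-\cL/190}\quad(|x-\cL|\le\cL/10),\qquad
\phi(x)\ll e^{-\cL/8}\quad(|x|\le\cL/2).
\end{equation}
Fix $y\in\mathcal Y$, and let $\sM$ be the compression of $\sM_y$ to $[-H,H]$. For a function $\theta\ge0$, let $D_\theta$ be the diagonal matrix with entries $\theta(X(n+l))$, $|l|\le H$, and put
\[
\mathcal N_y(\theta)=\big(\tr(\sM D_\theta)^{2j}\big)^{1/2j}.
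\]
This is the Schatten $2j$-norm of $D_\theta^{1/2}\sM D_\theta^{1/2}$. It is comparable to the operator norm, since $j\ge\log H$. We claim that
\begin{equation}\label{eq:schatten}
\big(\E_*\mathcal N_y(\phi)^{4j}\big)^{1/4j}\ll\Lambda^{-1/64}.
\end{equation}

The quantity $\mathcal N_y(\phi)^{4j}$ is a combination of functions $\exp(i\sum t_lX(n+l))$, with real $t_l$ and $\sum|t_l|\le4j$. The absolute values of its coefficients sum to at most $(2H+1)^{4j}=\exp(O(\Lambda^{1/10}))$. By Lemma \ref{lem:gauss}, it suffices to prove \eqref{eq:schatten} when the $X(n+l)$ are replaced by independent Gaussians $X_l$ of variance $\cL_*$, centered for $l\ne0$.

We use the following result \cite[\S4]{Tr}. Let $A$ be a square matrix of size $m\ge8$, with $\|A\|\le1$ and entries bounded by $\alpha$. Let $R$ be the projection onto a random set of coordinates, each chosen independently with probability $\varrho$. For $p\ge2\log m$, both $\|RAR\|$ and the largest column norm of $RA$ have $L^p$-norm $O(p\alpha+\sqrt{p\varrho})$.

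Apply this with $p=4j$ to the set $\{l\ne0:|X_l|>\cL/2\}$. Here $\varrho\ll e^{-\cL/8}$, and $\alpha\ll Y^{-1/4}$ by \eqref{eq:Psi}. The column bound allows us to adjoin the coordinate $l=0$. The remaining coordinates contribute $O(e^{-\cL/16})$ by \eqref{eq:phi}. Since $je^{-\cL/8}\asymp\Lambda^{-1/32}$, this proves \eqref{eq:schatten}.

\emph{The second weight.} Let $m=\lceil\Lambda^{1/10}\rceil$. Let $\phi^+$ be the Taylor polynomial of $\phi$ at $0$ of degree $2m-1$, plus $x^{2m}/(2m)!$. All derivatives of $\phi$ are bounded by $1$, so
\[
\phi\le\phi^+\le\phi+2x^{2m}/(2m)!.
\]
Hence $\mathcal N_y(\phi^+)\ll\mathcal N_y(\phi)+\Delta^{1/2}+\Delta$, where $\Delta=\max_{|l|\le H}X(n+l)^{2m}/(2m)!$. By Hoeffding's inequality, $X(n+l)$ has $L^p$-norm $O(\cL+\sqrt{p\cL})$ under $\E_*$. So $\Delta$ has $L^{4j}$-norm at most $O(j\cL/m)^m\ll\Lambda^{-1}$, and \eqref{eq:schatten} also holds for $\phi^+$. Define
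\[
w_1=\sum_{y\in\mathcal Y}\big(\Lambda^{1/80}\mathcal N_y(\phi^+)\big)^{2j}.
\]
Then $\E_*w_1^2\ll\Lambda^2\,O(\Lambda^{-1/320})^{4j}\ll Y^{-1}$, which completes (1).

Both weights are polynomials of degree $O(\Lambda^{3/20})$ in the $X(n+l)$. After they are expanded, the number of terms, the coefficients, the periods and the products $\prod p^{i_p}$ are all $\exp(O(\Lambda^{19/20}))$. So the weights are short.

\emph{The operator norm.} Let $n\in\cG$ and $y\in\mathcal Y$. Then $\mathcal N_y(\phi^+)<\Lambda^{-1/80}$. By \eqref{eq:phi}, the compression of $\sM_y$ to $\mathcal H\cap[n-H,n+H]$ has norm at most
\[
e^{\cL/190}\Lambda^{-1/80}\ll\Lambda^{-1/200}.
\]
Partition $\Z$ into intervals of length $\lfloor H/2\rfloor$. Since $\cG\subset\mathcal H$, each block of $1_\cG\sM_y1_\cG$ indexed by equal or adjacent intervals has norm $O(\Lambda^{-1/200})$. The same is then true of the sum of these blocks. By \eqref{eq:Psi} and Schur's test, the other entries contribute $\ll\sum_{l>H/3}(l/Y)^{-3}\ll Y^{-1}$. Passing from $\mathcal Y$ to a general $y$ costs $O(\Lambda^{-1})$.
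\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Apply Theorem \ref{thm:transfer} to $w_0$ and $w_1$, with $C$ large. Discard the exceptional forms and the irregular ones. Their number is within the stated bound.

Let $u_y=(c(n)b_n(y))_n\in\ell^2(\Z)$. Lemma \ref{lem:horo} gives
\[
\mu_g(\Psi)=\frac1Y\int h(Yy)\langle\sM_yu_y,u_y\rangle\frac{dy}{y^2}+O(\Lambda Y^{-1/9}).
\]
For the measure $Y^{-1}h(Yy)dy/y^2$, the integral of $\|u_y\|^2$ is $O(1)$. By Theorem \ref{thm:transfer} and Proposition \ref{prop:weights}(1), the integral of $\|u_y-1_\cG u_y\|^2$ is $O(e^{-\cL/200})$. Cauchy--Schwarz and Proposition \ref{prop:weights}(2) now give
\[
\mu_g(\Psi)\ll\Lambda^{-1/200}+e^{-\cL/400}\ll\Lambda^{-1/1000}.
\]
The argument applies to each parity of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a sequence $\Psi_1,\Psi_2,\dots$ in $C_c^\infty$ that is uniformly dense in $C_c$. For each power of two $K$, put into $\mathcal E$ every $k\in(K,2K]$ for which some eigenform is exceptional in Theorem \ref{thm:quant} for some $\Psi_i$ with $i\le i(K)$. If $i(K)\to\infty$ slowly enough, then $\mathcal E$ has both required properties.
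\end{proof}

\section{Reduction to a second difference}\label{sec:reduction}

In \S\ref{sec:period} we construct functions $V_k$ supported in $[\frac12,5]$ such that, uniformly in $k$,
\begin{equation}\label{eq:V}
V_k\ll1,\qquad\Re V_k\ge0,\qquad\Re V_k\gg1\text{ on }[2,3].
\end{equation}
For a weight $w$, put
\begin{align*}
S_g(N)&=N^{-3/2}\sum_{d\in\cD}\sqrt d\,w_g(d)L(\tfrac12,f\otimes\chi_d)V_k(d/N),\\
S_g^\natural(N)&=S_g(N)-2S_g(2N)+S_g(4N).
\end{align*}
Taking the second difference removes the main term, so we never have to evaluate it.

\begin{proposition}\label{prop:variance}
Let $w$ be short and let $K^{1-\delta}\le N\le K^{1+\delta}$. There are numbers $R_g\ge0$ with
\[
\sum_{g\in\cF}R_g^2\ll\Lambda^{O(1)}\frac{K^2}N(1+\E w^2)
\]
such that $S_g^\natural(N)\ll R_g+K^{-\eta}$ for all but $O(K^{1-\eta})$ forms $g\in\cF$.
\end{proposition}

\begin{proof}
See \S\ref{sec:variance}.
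\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Let $N=K^{1+o(1)}$ and $s_i=\Re S_g(2^iN)$. These numbers are nonnegative, by \eqref{eq:KZ} and \eqref{eq:V}. Choose $J$ with $2^J\asymp K^{\delta/3}$. We have
\[
s_0-2s_J+s_{2J}=\sum_{i=0}^{2J-2}\min(i+1,2J-1-i)\Re S_g^\natural(2^iN).
\]
Drop $s_{2J}$, bound $s_J$ by \eqref{eq:KZ} and Corollary \ref{cor:long}, and apply Proposition \ref{prop:variance} to the right side. For all but $O(K^{1-\eta})$ forms, this gives
\begin{equation}\label{eq:fund}
\frac1N\sum_{\substack{d\in\cD\\2N\le d\le3N}}|c(d)|^2w_g(d)\ll\E_gw+K^{-\eta}+R_g',\qquad
\sum_g(R'_g)^2\ll\Lambda^{O(1)}\frac{K^2}N.
\end{equation}

We may assume that $g$ is regular. Write $n=d\ell^2$ in the sum to be estimated. For $d\le K/Y^2$, Lemma \ref{lem:square} gives
\[
\Sigma_d\big(\sqrt{CKY/d}\big)\ll\Lambda^{O(1)}Y^{1/2}\,\Sigma_d\big(\sqrt{K/d}\big).
\]
By \eqref{eq:hecke}, these $d$ contribute $O(\Lambda^{O(1)}Y^{-1/2})$.

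For the other terms we have $\ell\ll Y^{3/2}$, so $(\ell,\Pi)=1$. The weight $w(\lambda,\ell^2n)$ is short, and it has the same law as $w$ under both $\E_g$ and $\E$. Apply \eqref{eq:fund} to it for $O(1)$ values $N\asymp KY/\ell^2$, multiply by $\tau(\ell)^4\ell^{-2}$, and sum over $\ell$. There are $K^{o(1)}$ exceptional sets, so their union is acceptable. The terms $R'_g$ combine to a family whose $\ell^2(\cF)$-norm is
\[
\ll\Lambda^{O(1)}(K/Y)^{1/2}\sum_{\ell\ll Y^{3/2}}\frac{\tau(\ell)^4}\ell\ll\Lambda^{O(1)}(K/Y)^{1/2}.
\]
By Chebyshev's inequality, this family exceeds $\Lambda^{-1}$ for only $O(K\Lambda^{O(1)}/Y)$ forms.
\end{proof}

\section{Bounds for the second difference}\label{sec:variance}

This section proves Proposition \ref{prop:variance}. Call a family of numbers indexed by $\cF$ \emph{negligible} if it is a sum $z_g+z_g'+z_g''$ with
\[
\max_g|z_g|\ll K^{-\eta},\qquad\sum_g|z_g'|^2\ll K^{1-\eta},\qquad\sum_g|z_g''|^4\ll K^{1-\eta}.
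\]
After decreasing $\eta$, such a family is $O(K^{-\eta})$ outside $O(K^{1-\eta})$ forms. Negligibility is preserved by multiplication by factors of size $K^{o(1)}$ that depend on $g$. By Minkowski's inequality, it is also preserved by superpositions of total mass $K^{o(1)}$.

\subsection{The moment as a period}\label{sec:period}
Let $T=C_0K$, where $C_0$ is a large absolute constant. Let
\[
\mathcal U=\{\rn(\xi)\bar\rn(\xi'):|\xi|,|\xi'|\le2/T\}.
\]
We use the Haar measure $d^\times y\,d\xi\,d\xi'$ in the coordinates $\ra(y)\rn(\xi)\bar\rn(\xi')$.

\begin{lemma}\label{lem:vector}
The representation of $\SL_2(\R)$ generated by $f$ contains a smooth vector
\[
F_g(x)=\sum_{m\ge1}\frac{\lambda_g(m)}{\sqrt m}W_k(\ra(m)x),\qquad W_k(\rn(\xi)x)=e(\xi)W_k(x),
\]
with the following properties, uniformly for $u\in\mathcal U$.
\begin{enumerate}
\item $\|F_g\|^2\ll L(1,\sym^2f)$, and $F_g(x\mathsf w)=(-1)^kF_g(x)$ for $\mathsf w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.
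\item The integral $I_k(u)=\int W_k(\ra(y)u)\,d^\times y$ satisfies $|I_k(u)-1|\le\frac12$.
\item $\int W_k(\ra(y)u)y^{it}d^\times y\ll(1+|t|)^{-2}$ for real $t$. Also $W_k(\ra(y)u)\ll e^{-y}$ for $y\ge C_1K$, with $C_1$ absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{app:special}.
\end{proof}

Let $U_i(2\cos\theta)=\sin((i+1)\theta)/\sin\theta$. Define
\[
P_0=1,\qquad P_i(\lambda;x)=U_i(\lambda)-2xU_{i-1}(\lambda)+x^2U_{i-2}(\lambda)\quad(i\ge1).
\]
For $r$ composed of primes in $\cP$, put $\mathbf P_r(\lambda,n)=\prod_{p^i\|r}P_i(\lambda_p;\chi_n(p)/\sqrt p)$. Expand
\begin{equation}\label{eq:expand}
w=\sum_{r\le Z}\beta_r(n)\mathbf P_r(\lambda,n),\qquad\text{so that}\qquad\E w^2=\sum_r\E(\beta_r^2\mathbf P_r^2)
\end{equation}
by Lemma \ref{lem:orth}. Each $\beta_r$ is a sum of $K^{o(1)}$ functions whose sizes and periods are $K^{o(1)}$.

For $d\in\cD$ and $q\ge1$, the standard formula for imprimitive Gauss sums reads
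\begin{equation}\label{eq:gauss}
\sum_{\substack{a\bmod dq\\(a,dq)=1}}\chi_d(a)e\Big(\frac{-am}{dq}\Big)
=\bar\iota\sqrt d\sum_{\substack{bb'=q\\b\mid m}}b\,\mu(b')\chi_d(b')\chi_d(m/b).
\end{equation}
Here $\iota$ is $1$ or $i$ according as $k$ is even or odd. Take $q=r$, multiply by $\lambda_g(m)m^{-s}$, sum over $m$ and continue analytically to $s=\frac12$. The identity $\sum_{i'\ge0}U_{i+i'}x^{i'}=(U_i-xU_{i-1})/(1-x\lambda+x^2)$ shows that the result is
\begin{equation}\label{eq:birch}
\bar\iota\sqrt{dr}\,\mathbf P_r(\lambda_g,d)L(\tfrac12,f\otimes\chi_d).
\end{equation}

For $Q\ge1$ and $(a,Q)=1$, put
\[
B_r(Q,a)=r^{-1/2}\,1_{\cD}(Q/r)\,\beta_r(Q/r)\,\chi_{Q/r}(a).
\]
The group $\Gamma$ acts freely on pairs $(v,v')$ of primitive row vectors with positive determinant. The orbits are represented by the pairs $((Q,a),(0,1))$, with $a$ taken modulo $Q$. We may therefore regard $B_r$ as an invariant function $B_r(v,v')$ of such pairs.

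Fix a smooth $\omega\ge0$ on $\R^2$ that is positive exactly on $(1,2)\times(-1,1)$, and put $\omega'(v)=\omega(v\mathsf w)$. For $s,s'>0$ let
\[
\Xi_{s,s'}(v,v')=\omega\big(v\ra(T)^{-1}/s\big)\,\omega'\big(v'\ra(T)/s'\big).
\]
Define $\Xi^\natural_{s,s'}$ in the same way from $\omega^\natural(v)=\omega(v)-2^{-3/2}\omega(v/2)$ and $\omega'^\natural(v)=\omega^\natural(v\mathsf w)$. Note that
\begin{equation}\label{eq:moment}
\int_0^\infty\omega^\natural(\rho v)\rho^{1/2}d\rho=0\qquad\text{for all }v.
\end{equation}
For an invariant $B$, define $\Phi[B,\Xi](x)=\sum_{v,v'}B(v,v')\Xi(vx,v'x)$. Let $x_1,x_2$ be the rows of $x$. Unfolding gives
\begin{multline}\label{eq:unfold}
\int_{\Gamma\backslash\SL_2(\R)}F_g\,\Phi[B,\Xi]\\
=\int_{\SL_2(\R)}\sum_{Q\ge1}\Xi(Qx_1,x_2)\sum_{a\bmod Q}B(Q,a)F_g\big(\rn(-a/Q)x\big)\,dx.
\end{multline}
For $\Xi=\Xi_{s,s'}$ or $\Xi^\natural_{s,s'}$, the integrand is supported on
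\begin{equation}\label{eq:support}
x=\ra(y)u,\qquad u\in\mathcal U,\qquad y\asymp\frac1{s'^2T},\qquad Q\asymp ss'T.
\end{equation}
The set of such $x$ has measure $O(T^{-2})$.

From now on, $s$ is determined by $r$ and $s'$ through
\[
ss'T=Nr.
\]
The function $\int\Xi_{s,s'}(Qx_1,x_2)\,d^\times s'$ is invariant under $x\mapsto\ra(y)x$. Integrating over $y$ in \eqref{eq:unfold}, and using \eqref{eq:birch} and \eqref{eq:expand}, we obtain
\[
S_g(N)=\iota T^2N^{-3/2}\sum_r\int_0^\infty\int F_g\,\Phi[B_r,\Xi_{s,s'}]\,d^\times s',
\]
provided that we define
\[
V_k(t)=T^2\iiint\omega\Big(\frac{t(1+\xi\xi')}\rho,\frac{tT\xi}\rho\Big)\,\omega'(\rho T\xi',\rho)\,I_k\big(\rn(\xi)\bar\rn(\xi')\big)\,d\xi\,d\xi'\,d^\times\rho.
\]
This function is supported in $[\frac12,5]$, and Lemma \ref{lem:vector}(2) gives \eqref{eq:V}.

Replacing $\Xi$ by $\Xi^\natural$ replaces $S_g$ by $S^\natural_g$. Moreover,
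\[
\Xi^\natural_{s,s'}(v,v')=\Xi^\natural_{s',s}(v'\mathsf w,-v\mathsf w),\qquad B_r(v',-v)=(-1)^kB_r(v,v').
\]
The second identity holds because the exchange replaces $a$ by $-a^{-1}$ modulo $Q$. By Lemma \ref{lem:vector}(1), the period is therefore symmetric in $s$ and $s'$. Hence
\begin{equation}\label{eq:period}
S_g^\natural(N)=2\iota T^2N^{-3/2}\sum_r\int_{s'\le s}\int F_g\,\Phi[B_r,\Xi^\natural_{s,s'}]\,d^\times s'.
\end{equation}

We split \eqref{eq:period} into three parts. The \emph{outer part} is the range $s'<K^{-0.255}$. In the remaining range we write
\[
1_\cD(n)=1_{(-1)^kn\equiv1,5,8,9,12,13\ (16)}\sum_{b\text{ odd},\ b^2\mid n}\mu(b)=\varrho^\flat(n)+\varrho^\sharp(n),
\]
according as $b\le K^{2\delta}$ or $b>K^{2\delta}$. This splits $B_r=B_r^\flat+B_r^\sharp$. The two contributions are the \emph{main part} and the \emph{sieve tail}.

For the outer part and the sieve tail, insert the Fourier expansion of $F_g$ and \eqref{eq:gauss} into \eqref{eq:unfold}. Use Lemma \ref{lem:vector}(3) first to truncate the expansion, and then to separate $W_k$ by Mellin inversion. In view of \eqref{eq:support}, each of these two parts is then, up to an exponentially small error, a superposition of total mass $K^{o(1)}$ of sums
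\begin{multline}\label{eq:model}
\frac1N\sum_{d\in\cD,\ \ell\ge1}(\varrho\beta_r)(d\ell^2)\,U\Big(\frac{d\ell^2}N\Big)\\
\times\sum_{bb'=r\ell^2}\frac{\mu(b')\chi_d(b')}{\sqrt{b'}}\sum_{m\le M/b}\frac{\lambda_g(bm)\chi_d(m)}{\sqrt m\,(bm)^{it}},
\end{multline}
multiplied by bounded factors that depend on $k$. Here $\varrho=1_\cD$ or $\varrho^\sharp$, and $M\ll KTs'^2$. The function $U$ is independent of $g$, is supported in a fixed compact subset of $(0,\infty)$, and has bounded derivatives. By \eqref{eq:moment}, $\int U=0$. In what follows we write $m=m_0m_1^2$ with $m_0$ squarefree.

\subsection{The outer part}
\begin{lemma}\label{lem:outer}
The outer part is negligible.
\end{lemma}

\begin{proof}
Here $\ell=1$ and $M\ll K^{1.49}$. We may fix $b$, $m_1$ and a dyadic range $m_0\asymp M_0$, because the sum of $1/m_1$ is $O(\Lambda)$. Put
\[
\alpha(m_0)=\frac1{N\sqrt{m_0}}\sum_{d\in\cD}\beta_r(d)U(d/N)\chi_d(b'm_0m_1^2).
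\]

Suppose first that $M_0\le K^{3/5}$. Detect the conditions $d\in\cD$ and $(d,m_1)=1$ by M\"obius inversion. Square divisors greater than $E^2$ contribute $O(K^{o(1)}N/E)$ to the sum over $d$. Each smaller square divisor contributes $O(K^{o(1)}m_0^{1/2})$ by the P\'olya--Vinogradov inequality, since any main term vanishes by $\int U=0$. Optimizing $E$ gives $\alpha(m_0)\ll K^{o(1)}N^{-1/2}m_0^{-1/4}$. By Deligne's bound, this range contributes
\[
\ll K^{o(1)}N^{-1/2}M_0^{3/4}\ll K^{-1/20+\delta}
\]
for every $g$.

Now suppose that $M_0>K^{3/5}$. By \eqref{eq:HB}, $\|\alpha\|_2^2\ll K^{o(1)}(N^{-1}+M_0^{-1})$. Separate the factor $q=bm_1^2$ using Deligne's bound and the relation
\[
\lambda_g(qm_0)=\sum_{i\mid(q,m_0)}\mu(i)\lambda_g(q/i)\lambda_g(m_0/i).
\]
By \eqref{eq:DI}, the sum over $\cF$ of the fourth powers is then
\[
\ll K^{o(1)}(K^2+M_0^2)(N^{-1}+M_0^{-1})^2\ll K^{0.98+3\delta}.\qedhere
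\]
\end{proof}

\subsection{The sieve tail}
\begin{lemma}\label{lem:tail}
The sieve tail is negligible.
\end{lemma}

\begin{proof}
Here $\ell>K^{2\delta}$, $\varrho^\sharp\ll K^{o(1)}$ and $d\ll D_\ell:=N/\ell^2$. Since $s'\le s$, we have $M\ll KNr$.

By Cauchy--Schwarz, \eqref{eq:HB} and Deligne's bound, the terms of \eqref{eq:model} with $m_0\le D_\ell$ contribute
\[
\ll K^{o(1)}N^{-1}\sum_{\ell>K^{2\delta}}D_\ell\ll K^{-2\delta+o(1)}
\]
for every $g$.

Write the other terms as $\sum_{n\le M}\alpha_n\lambda_g(n)$. An integer $n$ has $K^{o(1)}$ factorizations $n=bm_0m_1^2$. Also $b$ determines $b'$ and $\ell$, because $b'$ must be the squarefree part of $rb$. Cauchy--Schwarz over the factorizations, followed by \eqref{eq:HB} in dyadic ranges of $m_0>D_\ell$, gives
\[
\|\alpha\|_2^2\ll K^{o(1)}N^{-2}\sum_{\ell>K^{2\delta}}D_\ell\ll K^{-2\delta+o(1)}N^{-1}.
\]
By \eqref{eq:DI}, the sum over $\cF$ of the squares is
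\[
\ll K^{-2\delta+o(1)}(K^2+KN)/N\ll K^{1-\delta+o(1)}.\qedhere
\]
\end{proof}

\subsection{The main part}
The main part is $2\iota T^2N^{-3/2}\int F_g\Phi$, where
\[
\Phi=\sum_r\int_{K^{-0.255}\le s'\le s}\Phi[B_r^\flat,\Xi^\natural_{s,s'}]\,d^\times s'.
\]
This function does not depend on $g$.

\begin{lemma}\label{lem:norm}
We have $\|\Phi\|^2\ll\Lambda^2(N/T)^2(1+\E w^2)$.
\end{lemma}

\begin{proof}
We use the metaplectic groups $\widetilde\Gamma\subset\widetilde{\SL}_2(\R)$ and the character $\nu$ of Appendix \ref{app:eis}.

\emph{Step 1: passage to two variables.} Let $\gamma\in\Gamma$ have bottom row $(Q,a)$ with $Q>0$. Suppose that $n=Q/r$ is an integer with $(-1)^kn\equiv0,1\pmod4$. Then
\[
\chi_n(a)=\Big(\frac aQ\Big)\Big(\frac ar\Big)\quad(Q\text{ odd}),\qquad
\chi_n(a)=\Big(\frac Q{|a|}\Big)\Big(\frac{4(-1)^kr}a\Big)\quad(Q\text{ even}).
\]
By \eqref{eq:eta}, it follows that $B_r^\flat(Q,a)=\nu(\tilde\gamma)\mathsf b_r^\flat(\gamma)$, where $\tilde\gamma$ is the principal lift and $\mathsf b_r^\flat$ is a locally constant function on $\SL_2(\widehat\Z)$. More precisely, $\mathsf b_r^\flat$ is a combination of $K^{O(\delta)}$ indicator functions of congruence classes, with moduli and coefficients of size $K^{O(\delta)}$.

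Define $\widetilde B_r=\nu\mathsf b_r^\flat$ on all of $\widetilde\Gamma$. It is invariant under $\rn(\Z)$ on both sides. Indeed, this holds when $Q>0$, and every congruence class contains elements with $Q>0$.

Lift $v\mapsto\omega^\natural(v/s)$ to a genuine function $\tilde\omega_s$ on $\rn(\R)\backslash\widetilde{\SL}_2(\R)$. To do so, evaluate it at the bottom row of $(x,J)$ and multiply by the sign of $\Re J(i)$, which does not vanish on the support. Define $\tilde\omega'_{s'}$ likewise from $\omega'^\natural$. Put
\[
\mathcal K(\tilde x,\tilde x')=\sum_r\int\sum_{\gamma,\gamma'\in\rn(\Z)\backslash\Gamma}\widetilde B_r(\tilde\gamma\tilde\gamma'^{-1})\,\tilde\omega_s(\tilde\gamma\tilde x)\,\tilde\omega'_{s'}(\tilde\gamma'\tilde x')\,d^\times s',
\]
with the same range of $s'$ as in $\Phi$. The summands do not depend on the choice of lifts. We claim that
\begin{equation}\label{eq:diag}
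\Phi(x)=\pm\mathcal K(\tilde x\ra(T)^{-1},\tilde x\ra(T)).
\end{equation}
If $\gamma,\gamma'$ have bottom rows $v,v'$, then the orbit invariant $(Q,a)$ of $(v,v')$ is the bottom row of $\gamma\gamma'^{-1}$. So only the signs need to be checked. Choose the lifts so that $\tilde h=\tilde\gamma\tilde x\ra(T)^{-1}$ and $\tilde h'=\tilde\gamma'\tilde x\ra(T)$ both have $\Re J(i)>0$. In a nonzero term, their bottom rows lie in the cones $\{(\alpha,\beta):\alpha\ge|\beta|\}$ and $\{(\alpha,\beta):\beta\ge|\alpha|\}$ respectively. The set of all such pairs $(\tilde h,\tilde h')$ is connected, and on this set $\tilde h\ra(T^2)\tilde h'^{-1}$ has positive lower left entry. Hence $\tilde\gamma\tilde\gamma'^{-1}=\tilde h\ra(T^2)\tilde h'^{-1}$ is either always or never the principal lift. This proves \eqref{eq:diag}.

\emph{Step 2: mixing.} Split $\gamma$ and $\gamma'$ into congruence classes. This writes $\mathcal K$ as a superposition, of total mass $K^{O(\delta)}$, of products $E(\tilde x)E'(\tilde x')$, where
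\[
E(\tilde x)=\sum_{\substack{\gamma\in\rn(q\Z)\backslash\Gamma\\\gamma\equiv\gamma_0\ (q)}}\nu(\tilde\gamma)\tilde\omega_s(\tilde\gamma\tilde x),
\]
and $E'$ is defined similarly from $\bar\nu$ and $\tilde\omega'_{s'}$. The product of one function $E$ with the conjugate of another lives on a congruence quotient of $\SL_2(\R)$, and likewise for $E'$.

Both $E$ and its derivative along rotations are bounded by a constant times the number of primitive vectors of length $O(s)$ in $\Z^2x$. This number is $O(1+s^2)$, and it vanishes outside a set of measure $O(s^2)$. The $L^4$-norms are therefore $O(s^{1/2}+s^2)$, and similarly for $E'$. Since $ss'=K^{O(\delta)}$ and $K^{-0.255}\le s'\le s$,
\[
(s^{1/2}+s^2)(s'^{1/2}+s'^2)\ll K^{0.3825+O(\delta)}.
\]
Expand $|\mathcal K|^2$ and apply \eqref{eq:mixing} to each term. As $0.765-\frac{25}{32}<-0.016$, we obtain for small $\delta$
\begin{equation}\label{eq:mixed}
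\avg|\Phi|^2=\avg_{\tilde x,\tilde x'}|\mathcal K(\tilde x,\tilde x')|^2+O(K^{-0.01}).
\end{equation}
The error is $O((N/T)^2)$.

\emph{Step 3: the norm of $\mathcal K$.} By \eqref{eq:moment}, Lemma \ref{lem:eis} applies in each variable in turn. It gives
\begin{equation}\label{eq:Knorm}
\avg|\mathcal K|^2\ll\int_{\SL_2(\widehat\Z)}\int_{\R^2\times\R^2}\Big|\sum_r\mathsf b_r^\flat(\gamma)\Omega_r(v,v')\Big|^2dv\,dv'\,d\gamma,
\end{equation}
where $d\gamma$ is the Haar probability measure and
\[
\Omega_r(v,v')=\int\omega^\natural(v/s)\,\omega'^\natural(v'/s')\,d^\times s',\qquad\|\Omega_r\|_2\ll\Lambda Nr/T.
\]
Let $\mathsf b_r$ be the function obtained from $\mathsf b_r^\flat$ by restoring the full squarefree condition, read in $\widehat\Z$. Any $q$ divides $Q$ with probability at most $1/q$. Hence
\[
\|\mathsf b_r-\mathsf b_r^\flat\|_2^2\ll K^{o(1)}\sum_{b,b'>K^{2\delta}}[b,b']^{-2}\ll K^{-2\delta+o(1)}.
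\]
So we may replace $\mathsf b_r^\flat$ by $\mathsf b_r$ in \eqref{eq:Knorm}, at a cost $O((N/T)^2)$.

The functions $\mathsf b_r$ are orthogonal. To see this, let $r\ne r'$ and choose $p\in\cP$ at which their valuations differ. On the support of $\mathsf b_r\overline{\mathsf b_{r'}}$, neither $Q/r$ nor $Q/r'$ is divisible by $p^2$. So the valuations differ by exactly one, and $p\mid Q$. The product then depends on the $p$-adic component of $a$ only through a factor $(\frac ap)$. Given $Q$, this component is uniform on $\Z_p^\times$, so the mean is zero.

It remains to bound $\|\mathsf b_r\|_2$. Let $p\in\cP$ and $p^i\|r$. Consider the event that $Q/r$ is $p$-integral, is not divisible by $p^2$, and lies in a given class $n$ modulo $p$. Its probability is
\[
\frac p{p^2-1}\quad(i=0,\ p\nmid n),\qquad
\frac{p^{-i}}{p+1}\quad(i\ge1,\ p\nmid n),\qquad
\frac{p^{-i}(1-1/p)}{p+1}\quad(p\mid n).
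\]
By Lemma \ref{lem:orth}, each of these is at most $(1-p^{-2})^{-1}p^{-i-1}\int P_i(\lambda;x)^2d\sigma_x$, where $x=\chi_n(p)/\sqrt p$. Multiplying over $p$ gives
\[
\|\mathsf b_r\|_2^2\ll r^{-2}\,\E(\beta_r^2\mathbf P_r^2).
\]
By \eqref{eq:expand}, it follows that $\sum_r\|\mathsf b_r\|_2^2\|\Omega_r\|_2^2\ll\Lambda^2(N/T)^2\,\E w^2$. Together with \eqref{eq:mixed} and \eqref{eq:Knorm}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:variance}]
Let $R_g$ be the absolute value of the main part. The vectors $F_g$, $g\in\cF$, are mutually orthogonal, and $\|F_g\|^2\ll\Lambda^3$. Bessel's inequality and Lemma \ref{lem:norm} give
\[
\sum_gR_g^2\ll\Lambda^3T^4N^{-3}\|\Phi\|^2\ll\Lambda^5\frac{K^2}N(1+\E w^2).
\]
The other two parts of \eqref{eq:period} are negligible, by Lemmas \ref{lem:outer} and \ref{lem:tail}.
\end{proof}

\appendix

\section{Bounds for Eisenstein series}\label{app:eis}

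The group $\widetilde{\SL}_2(\R)$ consists of the pairs $(x,J)$, where $x\in\SL_2(\R)$ and $J$ is a holomorphic square root of $x_{21}z+x_{22}$ on $\HH$. The \emph{principal lift} of $x$ uses the principal square root. We lift $\rn(\xi)$ and $\ra(y)$ in this way. A function is \emph{genuine} if it changes sign with $J$. Let $\widetilde\Gamma$ be the preimage of $\Gamma$.

The multiplier of the Dedekind eta function is a genuine character $\nu$ of $\widetilde\Gamma$. Let $\gamma$ have bottom row $(Q,a)$ with $Q>0$. Petersson's formula \cite[Chapter 4]{Kn} states that, on the principal lift,
\begin{equation}\label{eq:eta}
\nu(\tilde\gamma)=\zeta(\gamma)\Big(\frac aQ\Big)\quad(Q\text{ odd}),\qquad
\nu(\tilde\gamma)=\zeta(\gamma)\Big(\frac Q{|a|}\Big)\quad(Q\text{ even}),
\end{equation}
where $\zeta(\gamma)$ is a root of unity that depends only on $\gamma$ modulo $24$. On $\Gamma(24)$ the character $\nu$ agrees with the theta multiplier, and $\nu^2$ is trivial.

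\begin{lemma}\label{lem:eis}
Let $\Theta$ be a function on $(\rn(\Z)\backslash\widetilde\Gamma)\times(\rn(\R)\backslash\widetilde{\SL}_2(\R))$ that is genuine in each variable, and smooth and compactly supported in the second. Suppose that $\Theta(\tilde\gamma,\cdot)/\nu(\tilde\gamma)$ depends only on $\gamma$ modulo $q$, and that
\[
\int_0^\infty\Theta(\tilde\gamma,\ra(\rho^{-2})\tilde x)\rho^{1/2}d\rho=0
\]
for all $\tilde\gamma$ and $\tilde x$. Then, uniformly in $q$,
\[
\avg_{\tilde x}\Big|\sum_{\gamma\in\rn(\Z)\backslash\Gamma}\Theta(\tilde\gamma,\tilde\gamma\tilde x)\Big|^2\ll\avg_{\gamma\bmod q}\int_{\R^2}|\Theta(\tilde\gamma,v)|^2dv.
\]
On the right, $|\Theta|$ is viewed as a function of the bottom row $v$ of its second argument.
\end{lemma}

\begin{proof}
We may assume that $24\mid q$. The sum is then an incomplete Eisenstein series for $\Gamma(q)$ with the theta multiplier. Let
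\[
\Theta_s(\tilde\gamma,\tilde x)=\int_0^\infty\Theta(\tilde\gamma,\ra(\rho^{-2})\tilde x)\rho^{2s}d^\times\rho.
\]
We use three standard facts (see \cite[Chapters II and IV]{MW} and \cite{GPS}).

First, the mean square is an absolute constant times
\[
\int_{\Re s=2}\big(\langle\Theta_s,\Theta_{1-\bar s}\rangle+\langle M(s)\Theta_s,\Theta_{\bar s}\rangle\big)\frac{ds}{2\pi i}.
\]
Here $M(s)$ is the intertwining operator, and the pairing averages over $\gamma$ modulo $q$ and over rotations. Second, $M(s)$ is unitary on $\Re s=\frac12$, and the contour may be moved to that line. Third, the only possible pole of $M(s)$ in $\Re s\ge\frac12$ is a simple one at $s=\frac34$. Indeed, its unramified factors are ratios $L(4s-2,\chi^2)/L(4s-1,\chi^2)$ of partial Dirichlet $L$-functions, and the remaining local integrals converge for $\Re s>\frac12$.

By hypothesis $\Theta_{3/4}=0$, so no residue occurs. On $\Re s=\frac12$, unitarity bounds the integral of the second term by that of the first. The Plancherel formula for the Mellin transform completes the proof.
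\end{proof}

\section{Special functions}\label{app:special}

The polynomials $P_i$ are of the classical Bernstein--Szeg\H{o} type.

\begin{lemma}\label{lem:orth}
For $|x|<1$, the measure $\sigma_x$ has mass $1$ and mean $2x$. The polynomials $P_i(\cdot\,;x)$ are orthogonal for $\sigma_x$, and $\int P_i^2\,d\sigma_x=1-x^2$ for $i\ge1$.
\end{lemma}

\begin{proof}
The $U_m$ are orthonormal for $\sigma_0$, and $(1-x\lambda+x^2)^{-1}=\sum_{m\ge0}U_m(\lambda)x^m$. This gives the mass. Put $\lambda=2\cos\theta$ and $z=(1-xe^{i\theta})^2$. For $m\ge1$ we have $P_m\sin\theta=\Im(e^{i(m+1)\theta}\bar z)$. Therefore
\[
\frac{P_m(\lambda;x)}{(1-x\lambda+x^2)^2}=\frac{\Im(e^{i(m+1)\theta}/z)}{\sin\theta}=U_m+2xU_{m+1}+3x^2U_{m+2}+\cdots.
\]
So $P_m$ is orthogonal to all polynomials of lower degree, and its squared norm is $1-x^2$. The mean follows from $P_1=\lambda-2x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:vector}]
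Let $F^0$ be the lift of $f$ to $\Gamma\backslash\SL_2(\R)$, normalized to have Whittaker function
\[
W^0(x)=\frac{(2\pi)^k}{\Gamma(k)}(x_{21}i+x_{22})^{-2k}e(x\cdot i).
\]
Then $W^0(\ra(y))=(2\pi y)^ke^{-2\pi y}/\Gamma(k)$ is a probability density for $d^\times y$. Fix a smooth probability density $\psi$ for $d^\times\rho$, supported in $[\frac12,2]$, with $\psi(\rho)=\psi(1/\rho)$. Define
\[
F_g(x)=\int\psi(\rho)F^0(x\ra(\rho))\,d^\times\rho,\qquad
W_k(x)=\int\psi(\rho)W^0(x\ra(\rho))\,d^\times\rho.
\]
The symmetry of $\psi$ gives the behavior under $\mathsf w$. By the unitarity of the Kirillov model and the Rankin--Selberg formula for $\|F^0\|$,
\[
\|F_g\|^2\asymp L(1,\sym^2f)\int|W_k(\ra(y))|^2d^\times y.
\]
The function $W_k(\ra(y))$ is a probability density bounded by $\max\psi$. This proves (1).

Let $u=\rn(\xi)\bar\rn(\xi')\in\mathcal U$. Evaluating a gamma integral gives
\[
\int W_k(\ra(y)u)y^{it}d^\times y=\frac{\Gamma(k+it)}{(2\pi)^{it}\Gamma(k)}\int\psi(\rho)A(\rho)z(\rho)^{-it}d^\times\rho,
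\]
where
\[
A(\rho)=\big((1+\xi\xi'-i\xi/\rho)(1+i\xi'\rho)\big)^{-k},\qquad
z(\rho)=\frac\rho{1+i\xi'\rho}-i\xi.
\]
We have $A=1+O(k/T)$, which proves (2) when $C_0$ is large. The first two derivatives of $A$ are bounded, and $z(\rho)-\rho$ is $O(1/T)$ together with its derivatives. Two partial integrations therefore bound the last integral by $O\big((1+|t|)^{-2}e^{O(|t|/T)}\big)$. Stirling's formula gives
\[
|\Gamma(k+it)|/\Gamma(k)\ll\exp\big(-c\min(t^2/k,|t|)\big)
\]
with $c>0$ absolute, and this absorbs the exponential factor. This proves the first part of (3). The second part follows from
\[
|W^0(\ra(y)u\ra(\rho))|=W^0\big(\ra(y\rho/(1+\xi'^2\rho^2))\big).\qedhere
\]
\end{proof}

\end{document}
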